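\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{The Profinite Rigidity Problem\\ for Free Solvable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The profinite rigidity problem for a finitely generated residually finite
group $\Gamma$ asks whether $\Gamma$ is determined, among all such groups, by
its profinite completion $\hat{\Gamma}$. Let $S_{n,d}$ be the free solvable
group of rank $n$ and derived length $d$. The answer for $S_{n,d}$ is known to
be positive when $d\leq2$.

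We show that it is negative for all $n\geq2$ and $d\geq3$. In fact, $S_{n,d}$
has infinitely many pairwise non-commensurable finitely generated subgroups
$H$ for which the natural map $\hat{H}\to\hat{S}_{n,d}$ is an isomorphism. In
particular, the genus of $S_{n,d}$ is infinite. Moreover, no algorithm decides
whether such a subgroup is equal, or isomorphic, to $S_{n,d}$. The subgroups
are constructed from aperiodic tilings of the plane.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a finitely generated residually finite group and let
$\hat{\Gamma}$ be its profinite completion. The \emph{genus} of $\Gamma$ is
the set of isomorphism classes of finitely generated residually finite groups
$H$ with $\hat{H}\cong\hat{\Gamma}$ or, equivalently, with the same finite
quotients as $\Gamma$. One calls $\Gamma$ \emph{profinitely rigid} if its
genus has a single element. By a theorem of Grunewald, Pickel and Segal
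\cite{GPS}, the genus of a virtually polycyclic group is finite. For other
solvable groups it can be infinite (Pickel \cite{Pi}) and even uncountable
(Nikolov and Segal \cite{NS}).

A relative form of the problem goes back to Grothendieck \cite{Gro}: can the
inclusion of a proper subgroup $H<\Gamma$ induce an isomorphism
$\hat{H}\to\hat{\Gamma}$? Such \emph{Grothendieck pairs} were found by
Platonov and Tavgen' \cite{PT} among finitely generated groups, and by Bridson
and Grunewald \cite{BG} among finitely presented ones. Bridson \cite{Br2}
later gave a finitely presented group with infinitely many non-isomorphic
finitely presented subgroups of this kind.

For many of the most familiar groups the genus is not known. A question of
Remeslennikov from the seventies asks whether free groups of finite rank are
profinitely rigid (\cite{Kou}, Problem 5.48), and the same question has been
asked for the free solvable groups
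\[
S_{n,d}=F_{n}/F_{n}^{(d)}
\]
(see \cite{NRR} and \cite{Wy}). Here $F_{n}$ is free of rank $n$ and
$F_{n}^{(d)}$ is its $d$-th derived subgroup. The case $S_{n,1}=\Z^{n}$ is
elementary. Recently, Wykowski \cite{Wy} proved that the free metabelian groups
$S_{n,2}$ are profinitely rigid. As far as we know, no case with $n\geq2$ and
$d\geq3$ has been decided.

Our purpose is to settle all of these remaining cases. Two groups are called
\emph{commensurable} if they have isomorphic subgroups of finite index. The
main result is:

\begin{thm}\label{thm:main}
Let $\Gamma=S_{n,d}$ with $n\geq2$ and $d\geq3$. For every sufficiently large
prime $p$ there is a finitely generated subgroup $H_{p}<\Gamma$ such that:
\begin{enumerate}
\item The inclusion induces an isomorphism $\hat{H}_{p}\to\hat{\Gamma}$.
\item $H_{p}$ is commensurable neither with $\Gamma$ nor with $H_{p'}$ for
$p'\neq p$.
\end{enumerate}
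\end{thm}

Being subgroups of $\Gamma$, the groups $H_{p}$ are residually finite. Together
with the theorem of Wykowski, this gives:

\begin{cor}\label{cor:rigid}
Let $n\geq2$. Then:
\begin{itemize}
\item For $d\leq2$, the group $S_{n,d}$ is profinitely rigid.
\item For $d\geq3$, the genus of $S_{n,d}$ is infinite, even up to
commensurability.
\end{itemize}
\end{cor}

Other changes of behavior between $d=2$ and $d=3$ are known. For $d\geq3$, free
solvable groups have finitely generated subgroups which are not closed in the
profinite topology (Agalakov \cite{Ag}), and their membership problem is
undecidable (Umirbaev \cite{Um}). Theorem \ref{thm:main} strengthens the first
of these results. Its proof is effective, and strengthens the second as well:

\begin{thm}\label{thm:undec}
Let $\Gamma=S_{n,d}$ with $n\geq2$ and $d\geq3$. There is a computable sequence
of finite subsets of $\Gamma$, generating subgroups $L_{1},L_{2},\ldots$, such
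that all the maps $\hat{L}_{k}\to\hat{\Gamma}$ are isomorphisms, while the set
\[
\{k\,|\,L_{k}=\Gamma\}=\{k\,|\,L_{k}\cong\Gamma\}
=\{k\,|\,L_{k}\text{ can be generated by }n\text{ elements}\}
\]
is not recursive.
\end{thm}

Undecidability results of this type, for other ambient groups, were obtained by
Bridson \cite{Br1}.

\begin{rem}
Our method says nothing about the genus of $F_{n}$ itself. Every finitely
generated subgroup of $F_{n}$ is closed in the profinite topology, so a
counterexample there cannot be a dense subgroup of $F_{n}$.
\end{rem}

Let us outline the proof. Its scheme resembles one in the work of Ben-Ezra and
Lubotzky \cite{BL} on automorphism groups of nilpotent groups. They compare two
extensions by showing that the map between the kernels becomes an isomorphism
after completion. This statement splits into a congruence subgroup property and
a strong approximation property. In the free nilpotent case they check it on
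abelian layers, which consist of the substitutions $x_{i}\mapsto x_{i}u_{i}$
with arbitrary central elements $u_{i}$.

We prove analogous properties for an inclusion of groups. Let $M$ be the last non-trivial
derived subgroup of $\Gamma$, let $Q=\Gamma/M$, and let $T$ be a $Q$-module.
For any $u_{1},\ldots,u_{n}\in T$, the substitution $x_{i}\mapsto u_{i}x_{i}$
defines a homomorphism $\Gamma\to T\rtimes Q$. Its first coordinate
$\delta:\Gamma\to T$ is a derivation, i.e.
$\delta(gh)=\delta(g)+g\delta(h)$. Consider the fiber product
\[
H=\Gamma\times_{T\rtimes Q}Q=\{g\in\Gamma\,|\,\delta(g)=0\}.
\]
If $\delta(M)=T$, we get a commutative diagram with exact rows
\begin{equation}\label{eq:diagram}
\begin{array}{ccccccccc}
1 & \to & M_{0} & \to & H & \to & Q & \to & 1\\
 &  & \downarrow &  & \downarrow &  & \|\\
1 & \to & M & \to & \Gamma & \to & Q & \to & 1
\end{array}
\end{equation}
in which $M/M_{0}\cong T$. The two properties hold for $M_{0}\to M$, and hence
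for $H\to\Gamma$, under the following condition on $T$. Call a module $T$ over
a group $Q$ \emph{aperiodic} if $Q$ has an abelian normal subgroup $B$ such
that, for every normal subgroup $K$ of finite index in $Q$, some element of
augmentation $1$ in the group ring $\Z[K\cap B]$ annihilates $T$.

\begin{thm}\label{thm:two}
Let $\Gamma$ be a group, $M$ an abelian normal subgroup, and $T$ an aperiodic
$\Gamma/M$-module. Let $\delta:\Gamma\to T$ be a derivation with
$\delta(M)=T$, and put $H=\delta^{-1}(0)$. Then:
\begin{enumerate}
\item (Congruence subgroup property) Every homomorphism from $H$ to a finite
group extends to $\Gamma$.
\item (Strong approximation) The image of $H$ is dense in $\hat{\Gamma}$.
\end{enumerate}
\end{thm}

The first part implies that $\hat{H}\to\hat{\Gamma}$ is injective, and the
second that it is surjective. Thus:

\begin{cor}\label{cor:iso}
Under the assumptions of Theorem \ref{thm:two}, the map
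$\hat{H}\to\hat{\Gamma}$ is an isomorphism.
\end{cor}

The difficulty is to make $H$ finitely generated. Finitely generated modules
without non-zero finite quotients over metabelian groups have been known since
P. Hall \cite{Ha}, but we need $T$ to be finitely \emph{presented}. We take for
$T$ the locally constant $\F_{p}$-valued functions on a space of tilings. It is
finitely presented because tilings are defined by local rules, and it is
aperiodic when there are no periodic tilings. The role of $T$ is parallel to
that of the finitely presented group without finite quotients in the fiber
products of Platonov and Tavgen' \cite{PT}. Tilings were used for other
decision problems in solvable groups by Lohrey and Steinberg \cite{LS}.

In \S\ref{sec:module} we prove Theorem \ref{thm:two}, give a criterion for $H$
to be finitely generated, and show how to recover the prime $p$ from $H$. In
\S\ref{sec:general} we construct $T$ and $\delta$ for a class of groups of the
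form $F_{n}/R''$. In \S\ref{sec:free} we specialize to free solvable groups and
prove Theorems \ref{thm:main} and \ref{thm:undec}.

\section{\label{sec:module}The case of an Aperiodic Module}

Modules are left modules, and $[g,h]=ghg^{-1}h^{-1}$. An abelian normal
subgroup $M$ of $\Gamma$ is a module over $Q=\Gamma/M$ by conjugation, and we
write it additively when we regard it in this way.

Let $T$ be a $Q$-module and $\delta:\Gamma\to T$ a derivation with
$\delta(M)=T$. Then $H=\delta^{-1}(0)$ is a subgroup. As $M$ acts trivially on
$T$, the restriction of $\delta$ to $M$ is a homomorphism of $Q$-modules, with
kernel $M_{0}=H\cap M$. Given $g\in\Gamma$, choose $m\in M$ with
$\delta(m)=\delta(g)$. Then $m^{-1}g\in H$. Hence
\[
\Gamma=MH,\qquad H/M_{0}\cong Q,\qquad M/M_{0}\cong T,
\]
as in diagram (\ref{eq:diagram}).

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $B\leq Q$ be as in the definition of an aperiodic module. For a normal
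subgroup $K$ of finite index in $Q$, denote by $\mathcal{E}(K)$ the set of
elements of augmentation $1$ in $\Z[K\cap B]$ which annihilate $T$. This set is
non-empty and invariant under conjugation by $Q$, and its elements commute with
each other. Every $\eta\in\mathcal{E}(K)$ satisfies $\eta M\subseteq M_{0}$,
and acts as the identity on each $Q$-module on which $K$ acts trivially.

(1) Let $f$ be a homomorphism from $H$ to a finite group, and let $K$ be the
image of $\ker f$ in $Q$. The abelian group $V=f(M_{0})$ is a quotient module
of $M_{0}$ on which $K$ acts trivially. Choose $\eta\in\mathcal{E}(K)$ and
define a homomorphism of abelian groups
\[
\varphi:M\to V,\qquad\varphi(m)=f(\eta m).
\]
For $m\in M_{0}$ we have $\varphi(m)=\eta f(m)=f(m)$. The map $\varphi$ does
not depend on the choice of $\eta$, because for $\eta'\in\mathcal{E}(K)$
\[
f(\eta m)=\eta'f(\eta m)=f(\eta'\eta m)=f(\eta\eta'm)=\eta f(\eta'm)=f(\eta'm).
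\]
Taking $\eta'=q^{-1}\eta q$ with $q\in Q$, we obtain
$\varphi(qm)=f(q\eta'm)=q\varphi(m)$. Therefore
$(m,h)\mapsto\varphi(m)f(h)$ is a homomorphism $M\rtimes H\to f(H)$. It is
trivial on $\{(m,m^{-1})\,|\,m\in M_{0}\}$, which is the kernel of the
multiplication map $M\rtimes H\twoheadrightarrow\Gamma$. So it descends to a
homomorphism on $\Gamma$ which extends $f$.

(2) Let $U$ be a normal subgroup of finite index in $\Gamma$, and let $K$ be
its image in $Q$. Then $K$ acts trivially on $M/(M\cap U)$. For
$\eta\in\mathcal{E}(K)$ and $m\in M$ we get
\[
m=\eta m+(1-\eta)m\in M_{0}+(M\cap U).
\]
Hence $M\subseteq HU$, and $\Gamma=MH=HU$.
\end{proof}

For the rest of the section, $F$ is the free group on $x_{1},\ldots,x_{n}$,
$P$ is a normal subgroup of $F$, and
\[
\Gamma=F/P',\qquad M=P/P',\qquad Q=F/P.
\]
We keep the assumption $\delta(M)=T$ and the notation $H,M_{0}$.

Let $e_{1},\ldots,e_{n}$ be the standard basis of $(\Z Q)^{n}$ and let
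$D:F\to(\Z Q)^{n}$ be the derivation with $D(x_{i})=e_{i}$. Its coordinates are
the Fox derivatives, and it factors through $\Gamma$. Let $I_{Q}$ be the
augmentation ideal of $\Z Q$. We use the following classical theorem of Magnus
\cite{Ma} (see also \cite{Bro}, Chapter II, \S5).

\begin{thm}\label{thm:magnus}
The sequence of $Q$-modules
\[
0\to M\overset{D}{\longrightarrow}(\Z Q)^{n}
\overset{\sigma}{\longrightarrow}I_{Q}\to0,\qquad\sigma(e_{i})=x_{i}-1,
\]
is exact, and $\sigma(D(g))=g-1$ in $\Z Q$ for every $g\in\Gamma$.
\end{thm}

Let $\tilde{\delta}:(\Z Q)^{n}\to T$ be the module homomorphism with
$\tilde{\delta}(e_{i})=\delta(x_{i})$, and denote $E=\ker\tilde{\delta}$. Then
$\delta=\tilde{\delta}\circ D$. In particular, $\tilde{\delta}$ is surjective
and $H=\{g\in\Gamma\,|\,D(g)\in E\}$.

\begin{prop}\label{prop:fg}
Suppose that the images of $h_{1},\ldots,h_{k}\in\Gamma$ generate $Q$, and that
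$D(h_{1}),\ldots,D(h_{k})$ generate the module $E$. Then $h_{1},\ldots,h_{k}$
generate $H$. If $T$ is a finitely presented $\Z Q$-module, then such elements
exist, so $H$ is finitely generated.
\end{prop}

\begin{proof}
The subgroup $H_{1}=\langle h_{1},\ldots,h_{k}\rangle$ is contained in $H$ and
maps onto $Q$, so it is enough to show that it contains $M_{0}$. Let $F_{1}$ be
free of rank $k$, let $\theta:F_{1}\to\Gamma$ send its generators to the
$h_{j}$, and let $P_{1}=\theta^{-1}(M)$. Denote by $D_{1},\sigma_{1}$ the maps
of Theorem \ref{thm:magnus} for the presentation $Q=F_{1}/P_{1}$. Define
$J:(\Z Q)^{k}\to(\Z Q)^{n}$ by $J(e_{j})=D(h_{j})$. Its image is $E$, and by
checking on generators we see that
\[
J\circ D_{1}=D\circ\theta,\qquad\sigma\circ J=\sigma_{1}.
\]
Let $m\in M_{0}$ and write $D(m)=J(v)$. Then $\sigma_{1}(v)=\sigma(D(m))=0$,
so $v=D_{1}(w)$ for some $w\in P_{1}$. Thus $D(m)=D(\theta(w))$ with
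$\theta(w)\in M$. As $D$ is injective on $M$, we get $m=\theta(w)\in H_{1}$.

For the second statement, consider the submodule of $E$ generated by $D(H)$. It
contains $D(M_{0})=E\cap\ker\sigma$. It is mapped onto $I_{Q}$ by $\sigma$,
since $H$ maps onto $Q$. Hence it is equal to $E$. If $T$ is finitely
presented, then $E$ is finitely generated, so finitely many elements of $D(H)$
generate it. Add to the corresponding elements of $H$ finitely many whose
images generate $Q$.
\end{proof}

It remains to tell the groups $H$ apart. Suppose that a group $G$ has an
abelian normal subgroup $L$ which contains all the others. Denote by $\pi(G)$
the set of primes $\ell$ such that some element of $G\setminus L$ fixes
infinitely many elements of $L/\ell L$. This set depends only on the
isomorphism class of $G$.

\begin{prop}\label{prop:prime}
Assume that $Q$ is torsion free, that $T$ is infinite of prime exponent $p$,
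and that some element $1\neq b\in Q$ acts trivially on $T$. Then
$\pi(G)=\{p\}$ for every finite index subgroup $G$ of $H$, and
$\pi(G)=\emptyset$ for every finite index subgroup $G$ of $\Gamma$.
\end{prop}

\begin{proof}
Since $I_{Q}$ is torsion free as an abelian group, Theorem \ref{thm:magnus}
gives embeddings $M\hookrightarrow(\Z Q)^{n}$ and
$M/\ell M\hookrightarrow(\F_{\ell}Q)^{n}$ for all primes $\ell$. Left
multiplication by an element of infinite order preserves no finite non-empty
subset of $Q$. Hence:
\begin{equation}\label{eq:fixed}
\text{no }1\neq q\in Q\text{ fixes a non-zero element of }M
\text{ or of }M/\ell M.
\end{equation}

Let $G$ have finite index in $H$ or in $\Gamma$, and put $L=G\cap M$. As $M$ is
non-zero and torsion free, and $pM\subseteq M_{0}$, we have $L\neq0$. If $g$
lies in an abelian normal subgroup of $G$, then $[g,[g,m]]=1$ for all $m\in L$,
i.e. $(g-1)^{2}L=0$. By (\ref{eq:fixed}), $g\in M$. So $L$ is the largest
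abelian normal subgroup of $G$, and $\pi(G)$ is defined.

Let $W=M/L$, and let $W[\ell]$ be the subgroup of elements killed by $\ell$.
There is an exact sequence of $G$-modules
\[
0\to W[\ell]\to L/\ell L\to M/\ell M,
\]
where the first map is $m+L\mapsto\ell m+\ell L$. By (\ref{eq:fixed}), the
fixed points of any $g\in G\setminus L$ in $L/\ell L$ are exactly its fixed
points in $W[\ell]$.

If $G$ has finite index in $\Gamma$, then $W$ is finite, so
$\pi(G)=\emptyset$. Suppose that $G$ has finite index in $H$. Then
$W_{0}=M_{0}/L$ is finite and $W/W_{0}\cong T$. For $\ell\neq p$ we have
$W[\ell]\subseteq W_{0}$, so $\ell\notin\pi(G)$. The image of $G$ in $Q$ has
finite index, so some $g\in G$ maps to a non-trivial power of $b$. Both $p$ and
$g-1$ map the infinite group $W$ into the finite group $W_{0}$. The
intersection of their kernels is therefore infinite, and $p\in\pi(G)$.
\end{proof}

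\section{\label{sec:general}The general case}

In this section we construct modules which satisfy all the assumptions of
\S\ref{sec:module}, and prove:

\begin{thm}\label{thm:general}
Let $F$ be a free group of finite rank and $R$ a normal subgroup such that
$F/R$ is torsion free, residually finite, and contains a copy of $\Z^{2}$. Then
$\Gamma=F/R''$ is residually finite, and the conclusion of Theorem
\ref{thm:main} holds for $\Gamma$.
\end{thm}

Throughout the section, $F$ is free on $x_{1},\ldots,x_{n}$ and
\[
A=F/R,\qquad Q=F/R',\qquad B=R/R',\qquad M=R'/R''.
\]
So we are in the setting of \S\ref{sec:module} with $P=R'$. The group $Q$ is
torsion free, because $A$ and $B$ are. The image in $A$ of an element $w$ of
$F$ or of $Q$ is denoted by $\bar{w}$.

A \emph{tile set} is a finite set $\Sigma$ with two relations
$\mathcal{H},\mathcal{V}\subseteq\Sigma\times\Sigma$. A \emph{tiling} is a map
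$\tau:\Z^{2}\to\Sigma$ such that
\[
(\tau(i,j),\tau(i+1,j))\in\mathcal{H},\qquad
(\tau(i,j),\tau(i,j+1))\in\mathcal{V}
\]
for all $i,j$. It is \emph{periodic} if it is invariant under a finite index
subgroup of $\Z^{2}$. We need the two main results of Berger \cite{Be}:

\begin{thm}\label{thm:berger}
There is a tile set which has a tiling but no periodic tiling. There is no
algorithm which decides whether a given tile set has a tiling.
\end{thm}

Fix a tile set $\Sigma$ without periodic tilings. For the sake of
\S\ref{sec:free}, we allow it to have no tilings at all. Fix also a prime
$p\geq|\Sigma|+2$, and identify $\Sigma$ with a subset of
$\F_{p}\setminus\{0,1\}$. For a profinite space $X$, let $C(X)$ be the ring of
locally constant functions $X\to\F_{p}$. The following facts are standard.

\begin{lem}\label{lem:functions}
\begin{enumerate}
\item An ideal of $C(X)$ contains every function which vanishes on its set of
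common zeros.
\item A subset of $C(X)$ which separates points generates $C(X)$ as a ring.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $f$ vanish on the common zeros of the ideal. By compactness, the ideal
contains $g_{1},\ldots,g_{k}$ with no common zero in $\{f\neq0\}$. Then
$f=f\cdot(1-\prod_{i}(1-g_{i}^{p-1}))$ lies in the ideal.

(2) Let $f\in C(X)$. The set of pairs of points at which $f$ takes different
values is compact, so finitely many members $g_{1},\ldots,g_{k}$ of the subset
separate all these pairs. Hence $f$ is a function of $g_{1},\ldots,g_{k}$, and
every function $\F_{p}^{k}\to\F_{p}$ is a polynomial.
\end{proof}

We now choose some data which depend only on $F$ and $R$. As $F$ does not
contain $\Z^{2}$, we have $R\neq1$. Let $r$ be a shortest non-trivial word in
$R$. After renumbering the generators and replacing $r$ by a cyclic permutation
of $r^{\pm1}$, we may assume that $r$ begins with $x_{1}$. By minimality, $r$
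traces a simple closed path in the Cayley graph of $A$, so it passes through
each edge at most once. Let $\partial:F\to\Z A$ be the derivation with
$\partial x_{1}=1$ and $\partial x_{i}=0$ for $i>1$. It factors through $Q$,
and $\partial w$ counts, with signs, the edges labeled $x_{1}$ along the path
of $w$. Hence
\[
\alpha:=\partial r=\sum_{b\in\Delta}\epsilon_{b}b,\qquad
\epsilon_{b}=\pm1,\quad1\in\Delta,\quad\epsilon_{1}=1,
\]
where the finite set $\Delta\subseteq A$ is in bijection with the occurrences
of $x_{1}^{\pm1}$ in $r$.

As $A$ is infinite and residually finite, it has a normal subgroup $N$ of
finite index greater than $|\Delta|$ such that the set $\Delta\Delta$, which
contains $\Delta$, is mapped injectively to $A/N$. For $a\in A$ we then have
\begin{equation}\label{eq:stab}
\Delta aN=\Delta N\quad\Longrightarrow\quad a\in N.
\end{equation}
Indeed, $a\in\Delta N$ because $1\in\Delta$, so we may assume $a\in\Delta$. By
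injectivity, $\Delta a=\Delta$. So $a$ has finite order, and $a=1$. Finally,
choose $c\in A\setminus\Delta N$ and $s,t\in N$ with
$\langle s,t\rangle\cong\Z^{2}$.

The group $A$ acts on the profinite space $\F_{p}^{A}$ by
$(a\xi)(b)=\xi(a^{-1}b)$. Write $\supp\xi=\{a\in A\,|\,\xi(a)\neq1\}$. Let $X$
be the set of all $\xi:A\to\Sigma\cup\{1\}$ such that $\supp\xi$ is a single
coset of $N$, and
\begin{equation}\label{eq:rules}
(\xi(a),\xi(as))\in\mathcal{H},\qquad(\xi(a),\xi(at))\in\mathcal{V}
\qquad\text{for all }a\in\supp\xi.
\end{equation}
Transferring tilings from a subgroup and marking the cosets of a finite index
subgroup are standard devices in symbolic dynamics; cf. \cite{CP}. The set $X$
is $A$-invariant. It is the disjoint union, over $aN\in A/N$, of the sets
$X_{a}=\{\xi\in X\,|\,\supp\xi=aN\}$. These are open and closed in $X$, and
$bX_{a}=X_{ba}$.

\begin{lem}\label{lem:X}
\begin{enumerate}
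\item $X$ is the set of common zeros of the $A$-translates of a single function
$f_{0}\in C(\F_{p}^{A})$. In particular, $X$ is closed.
\item $X$ is non-empty if and only if $\Sigma$ has a tiling.
\item $A$ has no finite orbit on $X$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\Theta$ be a transversal for $N$ in $A$, and let $\Lambda$ be a finite
symmetric generating set of $N$. An element $\xi\in\F_{p}^{A}$ lies in $X$ if
and only if the following hold for every $a\in A$:
\begin{itemize}
\item $\xi(a)\in\Sigma\cup\{1\}$, and exactly one element of $a\Theta$ lies in
$\supp\xi$.
\item If $a\in\supp\xi$, then $a\Lambda\subseteq\supp\xi$ and
(\ref{eq:rules}) holds at $a$.
\end{itemize}
The conditions for $a=1$ involve finitely many coordinates. Let $f_{0}$ be $0$
where they hold and $1$ elsewhere.

(2) If $\xi\in X$ and $a\in\supp\xi$, then $(i,j)\mapsto\xi(as^{i}t^{j})$ is a
tiling. Conversely, let $\tau$ be a tiling. Choose representatives $\nu$ for
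the left cosets of $\langle s,t\rangle$ in $N$, put
$\xi(\nu s^{i}t^{j})=\tau(i,j)$, and put $\xi=1$ outside $N$. Then $\xi\in X$.

(3) A point $\xi$ with a finite orbit is fixed by a normal subgroup $K$ of
finite index in $A$. By normality, $\xi(ak)=\xi(a)$ for all $a\in A$ and
$k\in K$. So the tilings obtained from $\xi$ in (2) are periodic, contrary to
the choice of $\Sigma$.
\end{proof}

We can now define the module. Let $T=C(X)$. The group $A$ acts on the ring $T$
by $({}^{a}f)(\xi)=f(a^{-1}\xi)$. For $\beta=\sum\beta_{a}a\in\Z A$ define an
invertible function $\omega_{\beta}\in T$ by
\[
\omega_{\beta}(\xi)=\prod_{a\in A}\xi(a)^{\beta_{a}}.
\]
Then $\omega_{\beta+\beta'}=\omega_{\beta}\omega_{\beta'}$ and
${}^{a}\omega_{\beta}=\omega_{a\beta}$. As $\partial$ is a derivation, the
formula
\begin{equation}\label{eq:action}
q\cdot f=\omega_{\partial q}\;{}^{\bar{q}}f\qquad(q\in Q,\ f\in T)
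\end{equation}
makes $T$ into a $Q$-module. An element $b\in B$ acts as multiplication by
$\omega_{\partial b}$. For $a\in A$, let $r_{a}\in B$ be the conjugate of $rR'$
by any preimage of $a$ in $Q$. Then $\partial r_{a}=a\alpha$, so $r_{a}$ acts
as multiplication by $\omega_{a\alpha}$.

\begin{lem}\label{lem:separate}
The functions $\omega_{a\alpha}$, $a\in A$, separate the points of $X$, and
hence generate the ring $T$. Moreover, $\omega_{a\alpha}(\xi)=\xi(a)$ whenever
$a\in\supp\xi$.
\end{lem}

\begin{proof}
Let $\xi\in X_{g}$. We have
$\omega_{a\alpha}(\xi)=\prod_{b\in\Delta}\xi(ab)^{\epsilon_{b}}$. As $\Delta$
is mapped injectively to $A/N$, at most one of the factors differs from $1$.
This gives the last statement, and also shows that
\[
\{a\in A\,|\,\omega_{a\alpha}(\xi)\neq1\}=g\Delta^{-1}N.
\]
If $g\Delta^{-1}N=h\Delta^{-1}N$, then $\Delta g^{-1}hN=\Delta N$, so $gN=hN$
by (\ref{eq:stab}). Thus the values $\omega_{a\alpha}(\xi)$ determine
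$\supp\xi$, and then they determine $\xi$ on its support. Now apply Lemma
\ref{lem:functions}(2).
\end{proof}

The next three propositions verify the assumptions of \S\ref{sec:module}.

\begin{prop}\label{prop:aperiodic}
The $Q$-module $T$ is aperiodic.
\end{prop}

\begin{proof}
Let $K$ be a normal subgroup of finite index in $Q$. Each $\xi\in X$ defines a
character $\chi_{\xi}:B\to\F_{p}^{*}$ by
$\chi_{\xi}(b)=\omega_{\partial b}(\xi)$. We claim that it is non-trivial on
$K\cap B$. Suppose not. For $k\in K$ and $a\in A$ we have
$r_{\bar{k}a}r_{a}^{-1}=[k,r_{a}]\in K\cap B$, and therefore
\[
\omega_{a\alpha}(\bar{k}^{-1}\xi)=\chi_{\xi}(r_{\bar{k}a})
=\chi_{\xi}(r_{a})=\omega_{a\alpha}(\xi).
\]
By Lemma \ref{lem:separate}, $\xi$ is fixed by the image of $K$ in $A$. This
contradicts Lemma \ref{lem:X}(3), and proves the claim.

By compactness, there are $b_{1},\ldots,b_{m}\in K\cap B$ such that for every
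$\xi\in X$ one of the values $\chi_{\xi}(b_{i})$ differs from $1$. The element
\[
\eta=\prod_{i=1}^{m}\bigl(1-(b_{i}-1)^{p-1}\bigr)\in\Z[K\cap B]
\]
has augmentation $1$, and it acts on $T$ as multiplication by the zero
function.
\end{proof}

\begin{prop}\label{prop:fp}
The $\Z Q$-module $T$ is finitely presented.
\end{prop}

\begin{proof}
By an $A$-ring we mean a commutative ring on which $A$ acts by automorphisms.
The free $A$-ring on one generator $z$ is the polynomial ring over $\Z$ in the
variables ${}^{a}z$, $a\in A$. The $A$-ring $C(\F_{p}^{A})$ has the
presentation $\langle z\,|\,p,\ z^{p}-z\rangle$, where $z$ stands for the
function $\xi\mapsto\xi(1)$. So by Lemmas \ref{lem:functions} and
\ref{lem:X}(1), the $A$-ring $T$ has the finite presentation
\begin{equation}\label{eq:ring}
T=\langle z\,|\,p,\ z^{p}-z,\ f_{0}\rangle.
\end{equation}
By Lemma \ref{lem:separate}, the element $y=\omega_{\alpha}$ also generates $T$
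as an $A$-ring. Write $y=\phi(z)$ and $z=\psi(y)$, where $\phi$ and $\psi$ are
polynomials in the translates of the variable. Substituting $\psi(y)$ for $z$
in the relations of (\ref{eq:ring}), and adding the relation
$y-\phi(\psi(y))$, we get a finite presentation of $T$ on the generator $y$.

Let $\Omega$ be the subring of $\Z B$ generated by the elements $r_{a}$. It is
commutative and invariant under conjugation by $Q$. Its action on $T$ is given
by a surjective homomorphism of $A$-rings $\Omega\to T$, sending $r_{a}$ to
${}^{a}y$. By the previous paragraph, the kernel $\mathfrak{a}$ of this
homomorphism is generated, as an ideal of $\Omega$, by the $Q$-conjugates of
finitely many elements $f_{1},\ldots,f_{k}$.

Let $\mathbf{1}\in T$ be the constant function. For each
$x\in\{x_{1}^{\pm1},\ldots,x_{n}^{\pm1}\}$ choose $g_{x}\in\Omega$ with
$x\cdot\mathbf{1}=g_{x}\cdot\mathbf{1}$. Let $\tilde{T}$ be the $\Z Q$-module
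with one generator $e$ and the finitely many relations
\[
f_{j}e=0,\qquad xe=g_{x}e.
\]
There is a surjection $\tilde{T}\to T$ with $e\mapsto\mathbf{1}$, and we claim
that it is injective. For each $x$ we have
$x\Omega e=\Omega xe\subseteq\Omega e$, and hence $\tilde{T}=\Omega e$. As
$\Omega$ is commutative, each $f_{j}$ annihilates the whole of $\tilde{T}$. The
same is then true for its conjugates, so $\mathfrak{a}\tilde{T}=0$. Finally, if
$g\in\Omega$ and $ge$ is mapped to $0$ in $T$, then $g\in\mathfrak{a}$, and so
$ge=0$.
\end{proof}

Let $u\in T$ be the characteristic function of $X_{c}$, and let
$\delta:F\to T$ be the derivation with
\[
\delta(x_{1})=u,\qquad\delta(x_{i})=0\quad(i>1).
\]
As $R'$ acts trivially on $T$, the restriction of $\delta$ to $R'$ is a
homomorphism. So $\delta$ vanishes on $R''$ and factors through $\Gamma$.

\begin{prop}\label{prop:onto}
One has $\delta(M)=T$.
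\end{prop}

\begin{proof}
Expanding $\delta(r)$ along the word $r$ gives
\[
\delta(r)=\sum_{b\in\Delta}\epsilon_{b}\,q_{b}\cdot u,
\]
where $q_{b}\in Q$ and $\bar{q}_{b}=b$. By (\ref{eq:action}), the function
$q_{b}\cdot u$ is non-zero exactly on $X_{bc}$. These sets are disjoint for
distinct $b\in\Delta$, and $1\in\Delta$. Hence $\delta(r)$ has no zeros in
$X_{c}$.

Let $v\in R$ be a preimage of $r_{c}$. The elements $r$ and $v$ act on $T$ as
multiplication by $\omega_{\alpha}$ and $\omega_{c\alpha}$. Applying $\delta$
to the identity $rv=[r,v]vr$, we obtain
\[
\delta([r,v])=(1-\omega_{c\alpha})\,\delta(r)-(1-\omega_{\alpha})\,\delta(v).
\]
Let $\xi\in X_{c}$. Then $\omega_{\alpha}(\xi)=1$, since
$\Delta\cap cN=\emptyset$. On the other hand,
$\omega_{c\alpha}(\xi)=\xi(c)\neq1$ by Lemma \ref{lem:separate}. So the
function $\delta([r,v])\in\delta(M)$ has no zeros in $X_{c}$.

Now, $\delta(M)$ is a $Q$-submodule of $T$. By Lemma \ref{lem:separate} it is
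an ideal, and by (\ref{eq:action}) its set of common zeros is $A$-invariant.
This set misses $X_{c}$, whose translates cover $X$, so it is empty. By Lemma
\ref{lem:functions}(1), $\delta(M)=T$.
\end{proof}

Denote $H(\Sigma,p)=\{g\in\Gamma\,|\,\delta(g)=0\}$. We summarize what has been
proved about this subgroup:

\begin{prop}\label{prop:summary}
Let $\Sigma$ be a tile set without periodic tilings and let $p\geq|\Sigma|+2$
be a prime. Then $H=H(\Sigma,p)$ is finitely generated, and
$\hat{H}\to\hat{\Gamma}$ is an isomorphism. In addition:
\begin{enumerate}
\item If $\Sigma$ has no tiling, then $H=\Gamma$.
\item If $\Sigma$ has a tiling, then $\pi(G)=\{p\}$ for every finite index
subgroup $G$ of $H$, while $\pi(G)=\emptyset$ for every finite index subgroup
$G$ of $\Gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{prop:onto}, the results of \S\ref{sec:module} apply. Finite
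generation follows from Propositions \ref{prop:fp} and \ref{prop:fg}, and the
isomorphism from Proposition \ref{prop:aperiodic} and Corollary \ref{cor:iso}.
If $\Sigma$ has no tiling, then $X=\emptyset$ and $T=0$. Otherwise, $X$ is
infinite by Lemma \ref{lem:X}, so $T$ is infinite of exponent $p$. The image of
$r^{p-1}$ in $Q$ acts trivially on $T$, and it is non-trivial because
$\partial(r^{p-1})=(p-1)\alpha\neq0$. So Proposition \ref{prop:prime} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
By Theorem \ref{thm:magnus}, $F/P'$ embeds in the wreath product
$\Z^{n}\wr(F/P)$ for every normal subgroup $P$ of $F$. By a theorem of
Gruenberg \cite{Gru}, this wreath product is residually finite whenever $F/P$
is. Applying this with $P=R$ and then with $P=R'$, we see that $\Gamma$ is
residually finite.

Let $\Sigma_{0}$ be a tile set with a tiling but no periodic tiling (Theorem
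\ref{thm:berger}). By Proposition \ref{prop:summary}, the groups
$H_{p}=H(\Sigma_{0},p)$, for primes $p\geq|\Sigma_{0}|+2$, have the required
properties.
\end{proof}

\section{\label{sec:free}The Free Solvable cases}

Let $n\geq2$ and $d\geq3$. Take $F=F_{n}$ and $R=F^{(d-2)}$, so that
\[
A=S_{n,d-2},\qquad Q=S_{n,d-1},\qquad\Gamma=S_{n,d}.
\]

\begin{proof}[Proof of Theorem \ref{thm:main}]
The factors $F^{(i)}/F^{(i+1)}$ are free abelian of rank at least $2$. Hence $A$
is torsion free, and its subgroup $F^{(d-3)}/F^{(d-2)}$ contains $\Z^{2}$. By
repeating the wreath product argument above, $A$ is residually finite. So
Theorem \ref{thm:general} applies.
\end{proof}

\begin{rem}
In the smallest case, $\Gamma=S_{2,3}$, we have $A=\Z^{2}$ and one can take
\[
r=[x_{1},x_{2}],\quad\alpha=1-x_{2},\quad s=x_{1},\quad t=x_{2}^{3},\quad
N=\langle s,t\rangle,\quad c=x_{2}^{2}.
\]
A point of $X$ is then a tiling written on every third row of the plane.
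\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:undec}]
Fix the data $r,N,c,s,t,\Theta,\Lambda$ of \S\ref{sec:general}, which do not
depend on the tile set. We first show that, given a tile set $\Sigma$ without
periodic tilings and a prime $p\geq|\Sigma|+2$, one can compute a finite
generating set of $H(\Sigma,p)$.

Free solvable groups have solvable word problem, by Theorem \ref{thm:magnus}
and induction on the derived length. So we can list all consequences of finitely
many relations in an $A$-ring or in a $\Z Q$-module. The presentation
(\ref{eq:ring}) can be written down from $\Sigma$ and $p$. The functions
$\omega_{\beta}$ and $u=({}^{c}z-1)^{p-1}$ are explicit polynomials in the
translates of $z$, since $z^{-1}=z^{p-2}$ in $T$. The polynomial $\psi$ and the
elements $g_{x}$ in the proof of Proposition \ref{prop:fp} exist, so they can be
found by search. This gives a finite presentation of the $\Z Q$-module $T$ on
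the generator $\mathbf{1}$, and an expression for $u$ in terms of $\mathbf{1}$.

By Proposition \ref{prop:onto}, $u$ generates the module $T$ as well. A further
search expresses $\mathbf{1}$ in terms of $u$. Changing generators, we obtain a
finite generating set of the kernel $E$ of $\tilde{\delta}:(\Z Q)^{n}\to T$.
Now search for a finite subset $\{h_{j}\}$ of $\Gamma$ whose image generates
$Q$, and such that the $D(h_{j})$ generate the submodule $E$. When these
conditions hold, they can be verified in finitely many steps. By Proposition
\ref{prop:fg}, the search terminates and its output generates $H(\Sigma,p)$.

Let $\Sigma_{1},\Sigma_{2},\ldots$ be an effective list of all tile sets, and
let $\Sigma_{0}$ have a tiling but no periodic tiling. Equip
$\Sigma_{k}\times\Sigma_{0}$ with the product relations. This tile set has no
periodic tiling, and it has a tiling if and only if $\Sigma_{k}$ does. Put
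$L_{k}=H(\Sigma_{k}\times\Sigma_{0},p_{k})$, where $p_{k}$ is the least prime
with $p_{k}\geq|\Sigma_{k}||\Sigma_{0}|+2$. By Proposition \ref{prop:summary},
the map $\hat{L}_{k}\to\hat{\Gamma}$ is always an isomorphism. Moreover,
$L_{k}=\Gamma$ if $\Sigma_{k}$ has no tiling, and $L_{k}\not\cong\Gamma$
otherwise. So the first two sets in the theorem coincide, and by Theorem
\ref{thm:berger} they are not recursive.

Finally, suppose that $L_{k}$ can be generated by $n$ elements. As its derived
length is at most $d$, there is a surjection $\Gamma\to L_{k}$. The induced
surjection $\hat{\Gamma}\to\hat{L}_{k}\cong\hat{\Gamma}$ is injective, because
finitely generated profinite groups are Hopfian. Since $\Gamma$ is residually
finite, it follows that $L_{k}\cong\Gamma$. The converse is clear, so the third
set is equal to the other two.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ag} S. A. Agalakov, Finite separability of groups and Lie algebras,
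Algebra i Logika 22 (1983).

\bibitem{BL} D. E.-C. Ben-Ezra and A. Lubotzky, The congruence subgroup problem
for finitely generated nilpotent groups, arXiv preprint (2020).

\bibitem{Be} R. Berger, The undecidability of the domino problem, Mem. Amer.
Math. Soc. 66 (1966).

\bibitem{Br1} M. R. Bridson, Decision problems and profinite completions of
groups, arXiv:0810.0390.

\bibitem{Br2} M. R. Bridson, The strong profinite genus of a finitely presented
group can be infinite, arXiv:1401.4084.

\bibitem{BG} M. R. Bridson and F. J. Grunewald, Grothendieck's problems
concerning profinite completions and representations of groups, Ann. of Math.
160 (2004).

\bibitem{Bro} K. S. Brown, Cohomology of Groups, Graduate Texts in Mathematics
87, Springer, 1982.

\bibitem{CP} D. Carroll and A. Penland, Periodic points on shifts of finite
type and commensurability invariants of groups, New York J. Math. 21 (2015).

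\bibitem{Gro} A. Grothendieck, Repr\'esentations lin\'eaires et
compactification profinie des groupes discrets, Manuscripta Math. 2 (1970).

\bibitem{Gru} K. W. Gruenberg, Residual properties of infinite soluble groups,
Proc. London Math. Soc. (3) 7 (1957).

\bibitem{GPS} F. J. Grunewald, P. F. Pickel and D. Segal, Polycyclic groups
with isomorphic finite quotients, Ann. of Math. 111 (1980).

\bibitem{Ha} P. Hall, On the finiteness of certain soluble groups, Proc. London
Math. Soc. (3) 9 (1959).

\bibitem{Kou} E. I. Khukhro and V. D. Mazurov (eds.), Unsolved Problems in
Group Theory. The Kourovka Notebook, arXiv:1401.0300.

\bibitem{LS} M. Lohrey and B. Steinberg, Tilings and submonoids of metabelian
groups, Theory Comput. Syst. 48 (2011).

\bibitem{Ma} W. Magnus, On a theorem of Marshall Hall, Ann. of Math. 40 (1939).

\bibitem{NS} N. Nikolov and D. Segal, Constructing uncountably many groups with
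the same profinite completion, arXiv:2107.08877.

\bibitem{NRR} G. A. Noskov, V. N. Remeslennikov and V. A. Roman'kov, Infinite
groups, J. Soviet Math. 18 (1982); Russian original 1979.

\bibitem{Pi} P. F. Pickel, Metabelian groups with the same finite quotients,
Bull. Austral. Math. Soc. 11 (1974).

\bibitem{PT} V. P. Platonov and O. I. Tavgen', Grothendieck's problem on
profinite completions and representations of groups, K-Theory 4 (1990).

\bibitem{Um} U. U. Umirbaev, Occurrence problem for free solvable groups,
Algebra and Logic 34 (1995).

\bibitem{Wy} J. Wykowski, The profinite rigidity of free metabelian groups,
arXiv preprint (2025).

\end{thebibliography}
\end{document}
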